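\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}
\usepackage[a4paper,centering]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Div}{div}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\e}{\epsilon}
\newcommand{\Ham}{\mathcal{H}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Tp}{\mathcal{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\sca}[1]{\langle #1\rangle}
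\begin{document}
\title[Ergodicity of fields with a finite dimensional heat bath]{Ergodicity
of nonlinear wave and Schr\"odinger equations with a heat bath on finitely
many modes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the Gibbs measure of the defocusing nonlinear wave equation on
$\T$ and $\T^2$, and of the defocusing nonlinear Schr\"odinger equation on
$\T$, is ergodic and mixing of all orders once a heat bath acts on a few
Fourier modes (all the other modes are neither forced nor damped). For the
Schr\"odinger equation two modes are enough and one is not. The proof
consists in taking H\"ormander's brackets on observables which are only
measurable.
\end{abstract}
\maketitle

\section{Introduction}

The Gibbs measures of the nonlinear wave and Schr\"odinger equations are
invariant under the respective flows (\cite{LRS}, \cite{Bo}, \cite{MV},
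\cite{OT}), but invariance does not explain how a field reaches
equilibrium. An isolated field need not do so: the Schr\"odinger equation
conserves mass and momentum, and in the cubic case it is completely
integrable. Statistical mechanics predicts that any contact with a heat
bath, even through very few degrees of freedom, is enough, because the
nonlinearity passes the heat on to the others. Results of this kind are
classical for systems with finitely many degrees of freedom (\cite{JP},
\cite{EPR}). Rey-Bellet and Thomas \cite{RT} set up a model in which a
nonlinear wave field is coupled to reservoirs through finitely many
variables, and proved that the Gibbs measure is invariant when the
temperatures are equal. To our knowledge, ergodicity has remained open for
every nonlinear field coupled to a bath in this way.

Approach to equilibrium is known when the bath acts on \emph{all} modes. We
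refer to Lebowitz, Mounaix and Wang \cite{LMW} and to Carlen, Fr\"ohlich and
Lebowitz \cite{CFL} for the Schr\"odinger equation (truncated, in the first
case), and to Tolomeo \cite{To1}, \cite{To2} for wave equations, up to the
hyperbolic $P(\Phi)_2$ model. There is also a large theory of equations with
\emph{degenerate} noise (see for instance \cite{EH}, \cite{HM1}, \cite{RX},
\cite{HM2}, and \cite{LWXZZ}, \cite{LXZ} for localized noise). In that
theory the high modes, forced or not, are always damped, and the damping
reduces the problem to finitely many unstable directions. No such reduction
is available for a finite dimensional bath.

In this paper we settle the question for the equations
\begin{gather}
\partial_t^2u+(1-\Delta)u+\wick{U'(u)}+\gamma\Pi\partial_tu
  =\sqrt{2\gamma}\,\Pi\dot W\qquad\text{on }\T\text{ or }\T^2,\label{e:wave}\\
\partial_tu+(i+\gamma\Pi)\bigl((1-\Delta)u+\nabla U(u)\bigr)
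  =\sqrt{2\gamma}\,\Pi\dot W\qquad\text{on }\T.\label{e:nls}
\end{gather}
Here $U$ is a confining polynomial of any degree $n\geq4$, the colons denote
Wick ordering, $\gamma>0$ is arbitrary, and $\Pi$ is a projection of
\emph{finite rank}. We show that the Gibbs measure is mixing if the bath
acts on the $2d+1$ lowest real modes in \eqref{e:wave}, where $d$ is the
dimension, or on two consecutive complex modes in \eqref{e:nls}. Every
initial law which is absolutely continuous with respect to the Gibbs measure
then converges to it, and the stationary dynamics has the Kolmogorov
property.

We use brackets in the spirit of Romito and Xu \cite{RX} for the three
dimensional Navier--Stokes equations. They reach the unforced modes through
the constant vector fields obtained by bracketing the nonlinearity with
forced directions. Since their dynamics is too weakly defined to be
differentiated, they compute only over short times, on a regularized
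problem, and leave the rest to the Markov property. Our dynamics is defined
only almost everywhere, and we too compute over short times. We cannot follow their
use of the strong Feller property, which rests on noise and dissipation at
high frequencies. We show instead that an observable whose evolution does
not feel the noise is invariant under translations along the forced modes,
then along their brackets, and finally along all modes. By the zero--one law
it is constant.

The difficulty is that such an observable has no regularity, and that the
intermediate brackets are in general singular with respect to the Gibbs
measure. We avoid them by comparing finitely many translated copies of the
dynamics over a time $s$. The singular terms have size $s^{2/3}$. A finite
difference in the translation parameter cancels them exactly, and their
squares are negligible compared with $s$.

Other ingredients have their own history. The extraction of the top degree
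of a polynomial drift is the saturation method of control theory
(\cite{AS}, \cite{Sa}, \cite{GHM}). Commutators were used to spread an
invariance property in infinite Hamiltonian systems with bulk noise in
\cite{FFL} and \cite{LO}. The passage from the absence of deterministic
observables to mixing is due to Foguel \cite{Fo}, and the construction of
the dynamics follows \cite{Bo} and \cite{DPD}.

Our results give no rate of convergence, and for the wave equation we show
that there is no spectral gap. We do not treat singular initial laws,
convergence in total variation, or baths at different temperatures.

Section \ref{s:results} describes the problem and states the main results
(Theorems \ref{t:mixing} and \ref{t:K}). In Section \ref{s:deterministic} we
prove that deterministic observables are constant, using the expansion of
Lemma \ref{l:expansion}, which is established in Section \ref{s:short}.
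Section \ref{s:saturation} shows that the brackets generate all modes, and
discusses sharpness. The construction of the dynamics and some auxiliary
facts are in the appendix.

\section{Formulation of the problem and main results}\label{s:results}

\subsection{Setting and notation}

Let $\T^d=(\R/2\pi\Z)^d$, with variable $\xi$. We treat two cases together.
\begin{itemize}
\item[(W)] $d\in\{1,2\}$. A state is a pair $x=(u,v)$ of real
distributions, $\Lambda x=((1-\Delta)u,v)$, $Jx=(v,-u)$, and $U$ is a real
polynomial on $\R$.
\item[(S)] $d=1$. A state is a complex function $x=u$,
$\Lambda=1-\Delta$, $J=-i$, and $U$ is a real polynomial in $|u|^2$, regarded
as a polynomial on $\C=\R^2$.
\end{itemize}
We call $u$ the \emph{field component} of $x$. Gradients refer to the real
$L^2$ product $\sca{\cdot,\cdot}$, for which $J$ is skew-symmetric. Let $\Tp$
be the space of states which are trigonometric polynomials, let $\pi_N$ be the
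projection onto the frequencies $|l|\leq N$, and let
$\omega_l=(1+|l|^2)^{1/2}$. The Hamiltonian is
\[
\Ham(x)=\tfrac12\sca{\Lambda x,x}+V(x),\qquad V(x)=\int_{\T^d}\wick{U(u)}\,d\xi,
\]
and \eqref{e:wave}, \eqref{e:nls} are instances of
\begin{equation}\label{e:abs}
dx=(J-\gamma\Pi)\nabla\Ham(x)\,dt+\sqrt{2\gamma}\,\Pi\,dW_t.
\end{equation}
Here $\gamma>0$, $\Pi$ is the orthogonal projection onto a finite dimensional
real subspace $E_0\subset\Tp$, and $W$ is a standard Brownian motion in
$E_0$. The temperature has been set to one. Any other value is obtained by
rescaling $x$ and $U$.

\begin{assumption}\label{a:main}
The potential and the bath satisfy the following conditions.
\begin{itemize}
\item[{[A1]}] (confinement) $U$ has even degree $n\geq4$ and positive
leading coefficient.
\item[{[A2]}] (forced modes) In case (W), $E_0$ contains $(0,1)$,
$(0,\cos\xi_i)$ and $(0,\sin\xi_i)$ for $1\leq i\leq d$. In case (S), $E_0$
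contains $\C e^{il\xi}+\C e^{i(l+1)\xi}$ for some $l\in\Z$.
\end{itemize}
\end{assumption}

Condition [A1] is in force throughout, while [A2] is used only through
Proposition \ref{p:saturation}. Fix $\e=1/(10n)$ and set
\begin{align*}
\text{(W)}&\quad \X=H^{-\e}\times H^{-1-\e},&\B&=H^{1-\e}\times H^{-\e},
  &\Cc&=W^{-\e/2,\infty},\\
\text{(S)}&\quad \X=L^2,&\B&=H^{1/2-\e},&\Cc&=C^{(1-\e)/2}.
\end{align*}
The phase space is $\X$. The free flow $S_t=e^{tJ\Lambda}$ is a strongly
continuous group of isometries on $\X$ and on $\B$. A \emph{test function} is
a function $\phi(x)=f(\sca{x,e_1},\dots,\sca{x,e_r})$ with $e_i\in\Tp$ and
$f$ smooth and bounded with all its derivatives. We write $\Delta_\Pi$ for the
Laplacian in the directions of $E_0$.

\subsection{The Gibbs measure}

Let $\mu_0$ be the centred Gaussian measure on $\X$ with covariance
$\Lambda^{-1}$. It is invariant under $S_t$. For a polynomial $Q$ and $d=2$,
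let $\wick{Q(\pi_Nu)}$ be the Wick ordering with respect to the variance of
$\pi_Nu$ under $\mu_0$. For $d=1$ the colons have no effect. In both cases
\begin{equation}\label{e:binomial}
\wick{Q(\pi_Nu+y)}=\sum_a\frac1{a!}\,\wick{\partial^aQ(\pi_Nu)}\,y^a .
\end{equation}
We use two classical facts (see \cite[Chapter V]{Si}, \cite{OT}, \cite{GKO}).
\begin{itemize}
\item[(G1)] For every $Q$ and $p<\infty$, $\wick{Q(\pi_Nu)}$ converges in
$L^p(\mu_0;\Cc)$. The limit is denoted by $\wick{Q(u)}$.
\item[(G2)] Let $Q(\xi,u)$ be the sum of $U(u)$ and of terms of degree less
than $n$ with smooth coefficients. Then
$\exp(-\int\wick{Q(\xi,\pi_Nu)}\,d\xi)$ converges in $L^p(\mu_0)$ for every
$p<\infty$.
\end{itemize}
For $d=1$, (G2) holds because $Q$ is bounded below. For $d=2$ it is Nelson's
estimate, whose proof is not affected by the lower order coefficients.

The Gibbs measure is $\mu=Z^{-1}e^{-V}\mu_0$, and it is equivalent to
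$\mu_0$. For $k\in\Tp$ put
\[
R_k(x)=\sca{\Lambda k,x}+\tfrac12\sca{\Lambda k,k}+V(x+k)-V(x),
\]
which is formally $\Ham(x+k)-\Ham(x)$. By the Cameron--Martin formula, if $x$
has law $\mu$ then $x-k$ has law $\mu^k=e^{-R_k}\mu$. If $h$ is the field
component of $k$, we can apply (G2) to $U(u)\pm p\,(U(u+h)-U(u))$ and obtain
\begin{equation}\label{e:expR}
\int e^{p|R_k|}\,d\mu<\infty\qquad\text{for every }p<\infty.
\end{equation}
Finally, let
\[
b=J\nabla V-\gamma\Pi\nabla\Ham,\qquad
L\phi=\sca{(J-\gamma\Pi)\nabla\Ham,\nabla\phi}+\gamma\Delta_\Pi\phi,
\]
and let $L^*$ be obtained from $L$ by changing $J$ into $-J$. By (G1), $b$
belongs to $L^p(\mu_0;\B)$, and $L\phi,L^*\phi\in L^p(\mu_0)$, for every test
function $\phi$ and every $p<\infty$.

\subsection{A truncated problem and the Markov solution}

Let $X^N$ be the solution of \eqref{e:abs} with $V$ replaced by
$V_N(x)=\int\wick{U(\pi_Nu)}\,d\xi$, where $N$ is so large that
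$E_0\subset\pi_N\Tp$. The low modes solve a finite dimensional equation and
the high modes follow the free flow. Initial conditions are always
independent of $W$. Set
\[
\zeta_t=\sqrt{2\gamma}\int_0^tS_{t-r}\Pi\,dW_r .
\]
The next theorem is proved in the appendix by standard methods.

\begin{thm}\label{t:markov}
Let $x$ have law $\mu_0$. For every $T>0$, $X^N$ converges in probability in
$C([0,T];\X)$ to a process $X_t=X_t(x)$, which satisfies
\begin{equation}\label{e:mild}
X_t=S_tx+\int_0^tS_{t-r}b(X_r)\,dr+\zeta_t .
\end{equation}
The process is Markov and leaves $\mu$ invariant. The operators
$P_tF(x)=\E[F(X_t(x))]$ form a strongly continuous contraction semigroup on
$L^2(\mu)$. For every test function $\phi$, as $s\downarrow0$,
\begin{equation}\label{e:generator}
s^{-1}(P_s\phi-\phi)\to L\phi,\qquad s^{-1}(P_s^*\phi-\phi)\to L^*\phi
\qquad\text{in }L^2(\mu).
\end{equation}
\end{thm}

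\subsection{Main results}

\begin{defn}
An observable $F\in L^2(\mu)$ is \emph{deterministic} if
$\|P_tF\|_{L^2(\mu)}=\|F\|_{L^2(\mu)}$ for all $t\geq0$.
\end{defn}

When $x$ has law $\mu$, the difference of the squares of these norms is
$\E|F(X_t)-P_tF(x)|^2$. So $F$ is deterministic if and only if, for each $t$,
$F(X_t)$ is almost surely a function of $x$, and then
\begin{equation}\label{e:det}
F(X_t(x))=P_tF(x)\qquad\text{a.\,s.}
\end{equation}
Conserved quantities are examples. Theorem \ref{t:rigid} below says that all
deterministic observables are constant, and both main results follow from
it.

\begin{thm}\label{t:mixing}
Under Assumption \ref{a:main}, for all $F,G\in L^2(\mu)$,
\[
\lim_{t\to\infty}\int G\,P_tF\,d\mu=\int F\,d\mu\int G\,d\mu .
\]
If the law of the initial condition is absolutely continuous with respect to
$\mu$, then $\Pb[X_t\in A]\to\mu(A)$ for every Borel set $A\subset\X$. In
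particular $\mu$ is the only invariant probability measure in this class.
\end{thm}
\begin{proof}
Fix $s>0$. The operator $I-P_s^*P_s$ is nonnegative and bounded. Its quadratic
form at $P_tF$ is $\|P_tF\|^2-\|P_{t+s}F\|^2$, which tends to $0$ as
$t\to\infty$. Hence $(I-P_s^*P_s)P_tF\to0$, and every weak limit point $F'$ of
$P_tF$ satisfies $P_s^*P_sF'=F'$. As $s$ is arbitrary, $F'$ is deterministic.
By Theorem \ref{t:rigid} it is a constant, necessarily $\int F\,d\mu$. This
proves the first claim. For the second, take $F=1_A$ and approximate the
initial density in $L^1(\mu)$ by bounded ones.
\end{proof}

\begin{thm}\label{t:K}
Under Assumption \ref{a:main}, let $(X_t)_{t\in\R}$ be the stationary process
with marginal $\mu$. For every $\tau>0$ the time shift $\theta_\tau$ is a
Kolmogorov automorphism, and so it is mixing of all orders. In particular,
for every $F\in L^1(\mu)$ and $\mu$-almost every $x$,
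\[
\frac1T\int_0^TF(X_t(x))\,dt\longrightarrow\int F\,d\mu\qquad\text{a.\,s.}
\]
\end{thm}
\begin{proof}
We use the theorem of Rokhlin and Sinai (see \cite[\S\S12--13]{Ro}). It says
that the Pinsker $\sigma$-field of an automorphism is contained in every
$\sigma$-field whose iterates increase to the whole $\sigma$-field, and that
the automorphism is Kolmogorov if its Pinsker $\sigma$-field is trivial.

Let $\mathcal P$ be the Pinsker $\sigma$-field of $\theta_\tau$, which is also
that of $\theta_{-\tau}$. It is contained in both $\sigma(X_t:t\leq0)$ and
$\sigma(X_t:t\geq0)$. By the Markov property it is contained in
$\sigma(X_0)$. Let $F(X_0)$ be bounded and $\mathcal P$-measurable. Every
$\theta_t$ commutes with $\theta_\tau$ and so preserves $\mathcal P$. Thus
$F(X_t)$ is $\mathcal P$-measurable, and hence a function of $X_0$. This
means that $F$ is deterministic, and it is constant by Theorem
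\ref{t:rigid}. The last claim is Birkhoff's theorem.
\end{proof}

\begin{rem}
Without the nonlinearity both theorems are false, since the energy of each
unforced mode is conserved. Two further limitations are proved in
Proposition \ref{p:sharp}: one complex mode is not enough in case (S), and
there is no spectral gap in case (W).
\end{rem}

\section{Deterministic observables}\label{s:deterministic}

This section is devoted to the following theorem.

\begin{thm}\label{t:rigid}
Under Assumption \ref{a:main} every deterministic observable is constant.
\end{thm}

Let $\K$ be the set of bounded deterministic observables. By \eqref{e:det}, a
bounded Borel function of a deterministic observable belongs to $\K$, so it
is enough to consider $F\in\K$. Clearly $P_s\K\subset\K$. Define the vector
space of \emph{invariant directions}
\[
\I=\{k\in\Tp:\ F(\cdot+tk)=F\ \text{ $\mu$-a.\,e., for all }F\in\K
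\text{ and }t\in\R\}.
\]
We shall prove that $\I=\Tp$, by means of two lemmas. The first recognizes
invariant directions from an integration by parts formula, and is proved in
the appendix.

\begin{lem}\label{l:fibre}
Let $F$ be bounded and measurable.
\begin{enumerate}
\item If $\int F\,(\Delta_\Pi\phi-\sca{\Pi\nabla\Ham,\nabla\phi})\,d\mu=0$ for
all test functions $\phi$, then $F(\cdot+k)=F$ a.\,e.\ for every $k\in E_0$.
\item If $k\in\Tp$ and
$\int F\,(\sca{\nabla\phi,k}-\phi\sca{\nabla\Ham,k})\,d\mu=0$ for all test
functions $\phi$, then $F(\cdot+tk)=F$ a.\,e.\ for every $t\in\R$.
\end{enumerate}
\end{lem}

The second is the main estimate of the paper, and is proved in Section
\ref{s:short}. By \eqref{e:binomial} and (G1), the derivatives $D^aR_k(x)$,
$a\geq1$, are defined for almost every $x$. They are bounded multilinear
forms on $\B$, with norms in every $L^p(\mu_0)$; see \eqref{e:productW} and
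\eqref{e:productS}. In particular $\sca{\nabla R_k,b}$ makes sense.

\begin{lem}\label{l:expansion}
Let $k\in\Tp$, $R=R_k$, and let $\phi$ be a test function. Let $x$ have law
$\mu$ and set $Y_s=X_s(x+k)-k$. Then, as $s\downarrow0$, in $L^1(\mu)$,
\begin{equation}\label{e:expansion}
\E\bigl[\phi(Y_s)e^{R(Y_s)-R(x)}\,\big|\,x\bigr]
=\phi+sL\phi+\phi\,(R\circ S_s-R)+s\,\mathcal A(R)+o(s),
\end{equation}
where
\[
\mathcal A(R)=\sca{\nabla\phi,(J+\gamma\Pi)\nabla R}
 +\phi\,\bigl(\sca{\nabla R,b}+\gamma\Delta_\Pi R\bigr).
\]
\end{lem}

The term $R\circ S_s-R$ is in general much larger than $s$. What matters is
that the right-hand side of \eqref{e:expansion} is \emph{affine} in $R$.

Let $U_n$ be the homogeneous part of $U$ of degree $n$. For $k\in\Tp$ with
field component $h$, define $\mathcal G(k)\in\Tp$ by
$\mathcal G(k)=(U_n'(h),0)$ in case (W) and $\mathcal G(k)=\nabla U_n(h)$ in
case (S).

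\begin{proof}[Proof of Theorem \ref{t:rigid}]
Let $F\in\K$, write $F_s=P_sF$, and let $\phi$ be a test function. Note that
$|F_s|\leq\|F\|_\infty$ and $F_s\to F$ in $L^2(\mu)$ as $s\downarrow0$.

\medskip\noindent\emph{Step 1: the forced directions are invariant.}
By \eqref{e:det}, $P_s(F\phi)=F_s\,P_s\phi$. Integrating against $\mu$ gives
$\int F\phi\,d\mu=\int F_sP_s\phi\,d\mu$, that is,
\[
\int F_s\,(P_s\phi-\phi)\,d\mu+\int F\,(P_s^*\phi-\phi)\,d\mu=0.
\]
Divide by $s$ and use \eqref{e:generator} to get
$\int F\,(L+L^*)\phi\,d\mu=0$. Since
$L+L^*=2\gamma(\Delta_\Pi-\sca{\Pi\nabla\Ham,\nabla\,\cdot\,})$, Lemma
\ref{l:fibre}(1) shows that $E_0\subset\I$.

\medskip\noindent\emph{Step 2: an identity for translated dynamics.}
Let $k\in\I$, let $j\geq0$ be an integer, and let $x$ have law $\mu$. Set
$Y^j_s=X_s(x+jk)-jk$. The laws of $x+jk$ and of $X_s(x+jk)$ are absolutely
continuous with respect to $\mu$. Using in turn the invariance of $F$ along
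$k$, formula \eqref{e:det}, and the invariance of $F_s\in\K$ along $k$, we
find that almost surely
\[
F(Y^j_s)=F(X_s(x+jk))=F_s(x+jk)=F_s(x).
\]
The process $Y^j$ leaves $\mu^{jk}=e^{-R_{jk}}\mu$ invariant. Apply this to
the function $F\phi\,e^{R_{jk}}$. We obtain
\begin{equation}\label{e:identity}
\int F\phi\,d\mu
=\E\bigl[F_s(x)\,\phi(Y^j_s)\,e^{R_{jk}(Y^j_s)-R_{jk}(x)}\bigr].
\end{equation}
The left-hand side does not depend on $j$.

\medskip\noindent\emph{Step 3: brackets of invariant directions are invariant.}
We claim that
\begin{equation}\label{e:bracket}
k\in\I\ \Longrightarrow\ J\mathcal G(k)\in\I,
\end{equation}
and that in case (W)
\begin{equation}\label{e:bracket2}
k=(0,h)\in\I\ \Longrightarrow\ Jk=(h,0)\in\I.
\end{equation}
For $q\geq1$ let $c_j=(-1)^{q-j}\binom qj$, $0\leq j\leq q$. Then
$\sum_jc_jj^a$ vanishes for $0\leq a<q$ and equals $q!$ for $a=q$. To prove
\eqref{e:bracket} we take $q=n-1$ and $g=\mathcal G(k)$. To prove
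\eqref{e:bracket2} we take $q=1$ and $g=k$. In both cases
\begin{equation}\label{e:difference}
\sum_{j=0}^qc_jR_{jk}(x)=q!\,\sca{g,x}+\text{constant}.
\end{equation}
In the second case this is immediate, because $V$ does not depend on $v$. In
the first, \eqref{e:binomial} shows that $R_{jk}(x)$ is a polynomial of
degree at most $n$ in $j$. The coefficient of $j^n$ does not depend on $x$.
Since $n-1\geq3$, the coefficient of $j^{n-1}$ is $\sca{\mathcal G(k),x}$ plus a
constant.

Multiply \eqref{e:identity} by $c_j$, sum over $j$, and apply Lemma
\ref{l:expansion} to each term. The terms $\phi+sL\phi$ cancel, and the
others are linear in $R_{jk}$ and vanish on constants. By
\eqref{e:difference},
\[
\int F_s\Bigl(\phi\,\sca{g,S_sx-x}
 +s\sca{\nabla\phi,(J+\gamma\Pi)g}+s\,\phi\,\sca{g,b}\Bigr)\,d\mu=o(s).
\]
As $g\in\Tp$, we have $s^{-1}\sca{g,S_sx-x}\to\sca{g,J\Lambda x}$ in
$L^2(\mu)$. With $k'=(J+\gamma\Pi)g$,
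\[
\sca{g,J\Lambda x+b}=\sca{g,(J-\gamma\Pi)\nabla\Ham}=-\sca{\nabla\Ham,k'}.
\]
Dividing by $s$ and letting $s\downarrow0$, we conclude that
\[
\int F\,\bigl(\sca{\nabla\phi,k'}-\phi\sca{\nabla\Ham,k'}\bigr)\,d\mu=0 .
\]
This holds for all $F\in\K$ and all $\phi$, so $k'\in\I$ by Lemma
\ref{l:fibre}(2). By Step 1, $\Pi g\in\I$. Hence $Jg\in\I$, as claimed.

\medskip\noindent\emph{Step 4: conclusion.}
By Steps 1 and 3 and Proposition \ref{p:saturation}, $\I=\Tp$. By Fubini's
theorem, for each $N$ the observable $F$ agrees $\mu_0$-almost everywhere with
a function of $(I-\pi_N)x$. The real Fourier coefficients of $x$ are
independent under $\mu_0$, so $F$ is constant by Kolmogorov's zero--one law.
\end{proof}

\section{Short time analysis and proof of Lemma \ref{l:expansion}}\label{s:short}

In this section $k$ and $R=R_k$ are fixed. We write $O(s^a)$ for a random
variable whose $L^p$ norm is $O(s^a)$ for every $p<\infty$, and we use $o(s)$
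in the same way.

\subsection{The energy difference along the free flow}

In general $R$ is not differentiable along the free flow. The next lemma is
the substitute for this. Any exponent larger than $\frac12$ would serve.

\begin{lem}\label{l:holder}
For every $p<\infty$ there is $C$ such that
$\|R\circ S_s-R\|_{L^p(\mu_0)}\leq Cs^{2/3}$ for $0\leq s\leq1$.
\end{lem}
\begin{proof}
By \eqref{e:binomial}, $R$ is the sum of a constant, of $\sca{\Lambda k,x}$,
and of finitely many terms
\[
I=\int f\,\wick{u^r}\,d\xi\quad\text{in case (W)},\qquad
I=\int f\,\wick{u^a\bar u^{r-a}}\,d\xi\quad\text{in case (S)},
\]
where $r\geq1$ and $f$ is a trigonometric polynomial. In this proof only, the
colons denote true Wick monomials also for $d=1$; ordinary monomials are
finite combinations of these. The increment of $\sca{\Lambda k,x}$ is $O(s)$.
The increment of $I$ lies in the $r$-th Wiener chaos, so by
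hypercontractivity it is enough to take $p=2$.

In case (W) the correlation of the $l$-th Fourier coefficient of $u$ at times
$0$ and $s$ is $\cos(s\omega_l)$, and
\[
1-\prod_i\cos(s\omega_{l_i})\leq\sum_i\bigl(1-\cos(s\omega_{l_i})\bigr).
\]
In case (S) the coefficient is multiplied by $e^{-is\omega_l^2}$. Let
$\kappa=1$ in case (W) and $\kappa=2$ in case (S). Wick's formula gives, in
both cases,
\[
\|I\circ S_s-I\|^2_{L^2(\mu_0)}\leq
C\sum_{l_1,\dots,l_r}|\hat f(l_1+\dots+l_r)|^2
\prod_{i=1}^r\omega_{l_i}^{-2}\,\sum_{i=1}^r\min(1,s^2\omega_{l_i}^{2\kappa}).
\]
For $d\leq2$ every convolution power of $\omega_l^{-2}$ is bounded by
$C\omega_l^{-11/6}$. Moreover $\min(1,t^2)\leq t^{4/3}$, and $\hat f$ has finite
support. By symmetry in the indices, the right-hand side is therefore at most
\[
Cs^{4/3}\sum_{l\in\Z^d}\omega_l^{4\kappa/3-2-11/6}.
\]
The exponent is $-5/2$ in case (W), where $d\leq2$, and $-7/6$ in case (S),
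where $d=1$. So the series converges.
\end{proof}

\subsection{Proof of Lemma \ref{l:expansion}}

\begin{proof}[Proof of Lemma \ref{l:expansion}]
Set $z_s=S_sx$. Recall that $x$ has law $\mu$.

\medskip\noindent\emph{Step 1: moments.}
The process $Y$ is stationary when it starts from $\mu^k$, and
$\mu=e^R\mu^k$. By the Cauchy--Schwarz inequality, \eqref{e:expR} and (G2),
every measurable $G\geq0$ satisfies, uniformly in $s$,
\begin{equation}\label{e:moments}
\E[G(Y_s)]\leq C\|G\|_{L^2(\mu^k)}\leq C\|G\|_{L^4(\mu)}
\leq C\|G\|_{L^8(\mu_0)} .
\end{equation}
Since $S_s$ preserves $\mu_0$, we also have
$\E[G(z_s)]\leq C\|G\|_{L^2(\mu_0)}$. Both $Y_s$ and $z_s$ tend to $x$ in $\X$ as
$s\downarrow0$. Let $G$ take values in a separable Banach space and belong to
every $L^p(\mu_0)$. Then these bounds and Lemma \ref{l:lusin} give
\begin{equation}\label{e:continuity}
G(Y_s)=G(x)+o(1),\qquad G(z_s)=G(x)+o(1).
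\end{equation}
By \eqref{e:expR} and \eqref{e:moments},
\begin{equation}\label{e:expW}
e^{|R(Y_s)-R(x)|}=O(1).
\end{equation}

\medskip\noindent\emph{Step 2: the trajectory.}
From \eqref{e:mild} and $S_sk-k=\int_0^sS_{s-r}J\Lambda k\,dr$ we get
\[
Y_s=z_s+\zeta_s+\eta_s,\qquad
\eta_s=\int_0^sS_{s-r}b_k(Y_r)\,dr,\qquad b_k=b+(J-\gamma\Pi)\nabla R .
\]
By (G1), $b_k\in L^p(\mu_0;\B)$ for every $p<\infty$. Hence
\eqref{e:continuity} and the strong continuity of $S_t$ imply
\begin{equation}\label{e:eta}
\eta_s=s\,b_k(x)+o(s)\qquad\text{in }\B.
\end{equation}
The variable $\zeta_s$ is a centred Gaussian, independent of $x$, with values
in a fixed finite dimensional subspace of $\Tp$. Its covariance is
$2\gamma s\Pi+O(s^2)$, so $\zeta_s=O(s^{1/2})$.

\medskip\noindent\emph{Step 3: Taylor expansions.}
With $y=\zeta_s+\eta_s\in\B$ we have, almost surely,
\begin{equation}\label{e:taylor}
R(Y_s)-R(z_s)=\sum_{a=1}^{n-1}\frac1{a!}D^aR(z_s)(y,\dots,y).
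\end{equation}
Indeed, the identity is exact when $V$ is replaced by $V_N$ in the definition
of $R$. The laws of $Y_s$ and $z_s$ are absolutely continuous with respect to
$\mu_0$, so the left-hand side converges in probability as $N\to\infty$. The
right-hand side converges by (G1), \eqref{e:productW} and
\eqref{e:productS}, since $\pi_Ny\to y$ in $\B$.

Put $\rho=R(Y_s)-R(z_s)$ and $w=R(z_s)-R(x)$. From now on, a function written
without argument is evaluated at $x$. By \eqref{e:continuity}, \eqref{e:eta}
and \eqref{e:taylor},
\[
\rho=\sca{\nabla R(z_s),\zeta_s}+s\sca{\nabla R,b_k}
 +\tfrac12D^2R(z_s)(\zeta_s,\zeta_s)+o(s).
\]
In particular $\rho=O(s^{1/2})$. By Lemma \ref{l:holder} and (G2),
$w=O(s^{2/3})$. Thus $w^2$, and the product of $w$ with any $O(s^{1/2})$ term,
are $o(s)$. Using \eqref{e:expW} and $|e^t-1-t-\frac12t^2|\leq|t|^3e^{|t|}$, we
obtain
\[
e^{\rho+w}=1+w+\rho+\tfrac12\sca{\nabla R(z_s),\zeta_s}^2+o(s).
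\]
The test function depends on finitely many modes, and
\[
\phi(Y_s)=\phi+\sca{\nabla\phi(z_s),\zeta_s}
 +s\sca{\nabla\phi,J\Lambda x+b_k}+\tfrac12D^2\phi(z_s)(\zeta_s,\zeta_s)+o(s).
\]

\medskip\noindent\emph{Step 4: conclusion.}
Multiply the last two expansions and take the conditional expectation given
$x$. Both $z_s$ and $w$ are functions of $x$, so the terms linear in $\zeta_s$
vanish. In the quadratic terms we may replace $z_s$ by $x$, by
\eqref{e:continuity}. The result is $\phi+\phi w+s\,\Xi+o(s)$, where
\begin{multline*}
\Xi=\sca{\nabla\phi,J\Lambda x+b_k}+\gamma\Delta_\Pi\phi
 +2\gamma\sca{\nabla\phi,\Pi\nabla R}\\
 +\phi\,\bigl(\sca{\nabla R,b_k}+\gamma\Delta_\Pi R+\gamma|\Pi\nabla R|^2\bigr).
\end{multline*}
Substitute $b_k=b+(J-\gamma\Pi)\nabla R$. The first line becomes
$L\phi+\sca{\nabla\phi,(J+\gamma\Pi)\nabla R}$. In the second line the two terms
$\pm\gamma|\Pi\nabla R|^2$ cancel, and $\sca{\nabla R,J\nabla R}=0$. This last
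pairing is legitimate: in case (S), $\nabla R\in L^2$, and in case (W) the
second component of $\nabla R$ is smooth. Hence $\Xi=L\phi+\mathcal A(R)$.
\end{proof}

\section{Saturation of the modes and sharpness}\label{s:saturation}

\begin{prop}\label{p:saturation}
Under Assumption \ref{a:main}, let $\I\subset\Tp$ be a real vector space which
contains $E_0$ and satisfies \eqref{e:bracket} and, in case (W),
\eqref{e:bracket2}. Then $\I=\Tp$.
\end{prop}
\begin{proof}
\underline{Case (W)}. Let $\mathcal Z=\{h:(0,h)\in\I\}$. If $h\in\mathcal Z$, then
$(h,0)\in\I$ by \eqref{e:bracket2}, and so $h^{n-1}\in\mathcal Z$ by
\eqref{e:bracket}. By polarization, $\mathcal Z$ contains every product of
$n-1$ of its elements. Since $1\in\mathcal Z$, it is an algebra. It contains
$\cos\xi_i$ and $\sin\xi_i$, hence all real trigonometric polynomials. One
more application of \eqref{e:bracket2} gives $\I=\Tp$.

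\underline{Case (S)}. Let $\mathcal Z=\I\cap i\I$, which is a complex vector
space. If $h\in\mathcal Z$, then \eqref{e:bracket} applied to $h$ and to $ih$
shows that $|h|^{n-2}h\in\mathcal Z$. Write $e_l=e^{il\xi}$, and assume that
$e_l,e_{l+1}\in\mathcal Z$. For $h=e_l+e^{i\vartheta}e_{l+1}$ we have
\[
|h|^{n-2}h=e_l\,(1+e^{i\vartheta}e_1)^{n/2}(1+e^{-i\vartheta}e_{-1})^{n/2-1}
=\sum_{r=1-n/2}^{n/2}\binom{n-1}{n/2-1+r}e^{ir\vartheta}e_{l+r}.
\]
This lies in $\mathcal Z$ for every $\vartheta$, so each $e_{l+r}$ in the sum lies
in $\mathcal Z$. Since $n\geq4$, these include $e_{l-1}$ and $e_{l+2}$. By [A2] and
induction, $\mathcal Z=\Tp$.
\end{proof}

\begin{prop}\label{p:sharp}
\begin{enumerate}
\item In case (S), if $E_0=\C e^{il\xi}$ for some $l$, then $\mu$ is not
ergodic.
\item In case (W), for every $E_0$ and $t>0$, the operator $P_t$ has norm one on
the functions of mean zero in $L^2(\mu)$.
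\end{enumerate}
\end{prop}
\begin{proof}
(1) Let $M_N(u)=\sum_{|j|\leq N}(j-l)|\hat u_j|^2$. The truncated Hamiltonian is
invariant under translations and phase rotations, and the bath acts only on
$\hat u_l$. So $M_N$ is constant along $X^N$. Under $\mu_0$ the terms of $M_N$
are independent and have summable variances. The means converge, because the
contributions of $j|\hat u_j|^2$ cancel in pairs. Hence $M_N$ converges in
$L^2(\mu_0)$ to a non-constant function $M$. By \eqref{e:uac} and Lemma
\ref{l:lusin}, $M(X_t)=M(x)$ almost surely.

(2) Under $\mu$ the component $v$ is a white noise. Let $F_l$ be
$\sca{v,\cos(l\cdot\xi)}$ normalized in $L^2(\mu)$; it has mean zero. Let $x$
have law $\mu$ and $y_t=X_t-S_tx$. By \eqref{e:mild} and stationarity,
\[
\sum_l\omega_l^{-2\e}\,\E|F_l(y_t)|^2\leq C\,\E\|y_t\|_\B^2<\infty .
\]
As $\sum_l\omega_l^{-2\e}=\infty$, we have $\inf_l\E|F_l(y_t)|^2=0$. Finally
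$F_l(S_tx)$ is a function of $x$, so
\[
1-\|P_tF_l\|^2=\E|F_l(X_t)-P_tF_l(x)|^2\leq\E|F_l(y_t)|^2.\qedhere
\]
\end{proof}

\appendix
\section{Appendix}

\subsection{Products, and functions defined almost everywhere}

For $0\leq a\leq n$ we have
\begin{align}
\|fy_1\cdots y_a\|_{H^{-\e}}&\leq C\|f\|_\Cc\prod_i\|y_i\|_{H^{1-2\e}}
 &&\text{in case (W)},\label{e:productW}\\
\|fy_1\cdots y_a\|_{L^1}&\leq C\|f\|_\Cc\prod_i\|y_i\|_{H^{1/2-\e}}
 &&\text{in case (S)}.\label{e:productS}
\end{align}
The first bound follows from two standard estimates:
$\|fg\|_{H^{-\e}}\leq C\|f\|_{W^{-\e/2,\infty}}\|g\|_{H^\e}$, and the fact that for
$d\leq2$ a product of $a\geq1$ functions in $H^{1-2\e}$ lies in
$H^{1-2a\e}\subset H^\e$. The second follows from $H^{1/2-\e}\subset L^n$.

A family of probability measures is \emph{uniformly absolutely continuous}
with respect to $m$ if it gives uniformly small mass to sets of small
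$m$-measure.

\begin{lem}\label{l:lusin}
Let $m$ be a probability measure on a Polish space. Let $Z_j\to Z$ in
probability, and assume that the laws of the $Z_j$ are uniformly absolutely
continuous with respect to $m$. If $G_j\to G$ in $m$-measure, with values in a
separable Banach space, then $G_j(Z_j)\to G(Z)$ in probability.
\end{lem}
\begin{proof}
The law of $Z$ is absolutely continuous, by the portmanteau theorem and the
outer regularity of $m$. Choose a continuous $\widetilde G$ close to $G$ in
$m$-measure. For large $j$, both $G_j(Z_j)-\widetilde G(Z_j)$ and
$G(Z)-\widetilde G(Z)$ are small in probability, and
$\widetilde G(Z_j)\to\widetilde G(Z)$.
\end{proof}

\subsection{Proofs of Lemma \ref{l:fibre} and Theorem \ref{t:markov}}

\begin{proof}[Proof of Lemma \ref{l:fibre}]
Let $E'=E_0$ in case (1) and $E'=\R k$ in case (2). Write $x=a+x'$, where $a$
is the projection of $x$ onto $E'$ which is orthogonal for
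$\sca{\Lambda\cdot,\cdot}$. Under $\mu_0$, $a$ and $x'$ are independent. Under
$\mu$, the conditional law of $a$ given $x'$ has density proportional to
\[
w(a)=\exp\bigl(-\tfrac12\sca{\Lambda a,a}-V(a+x')\bigr).
\]
For almost every $x'$ this function is integrable and, by
\eqref{e:binomial}, it is the exponential of a polynomial. Moreover
$\partial_ew=-\sca{\nabla\Ham,e}\,w$ for $e\in E'$.

Use the test functions $f(a)\psi(x')$, where $\psi$ is an arbitrary test
function and $f$ runs over a countable subset of $C_c^\infty(E')$ which is
$C^2$-dense on each ball. It follows that for almost every $x'$ the bounded
function $\widetilde F(a)=F(a+x')$ satisfies, for all $f\in C_c^\infty(E')$,
\[
\int\widetilde F\,\Div(w\nabla f)\,da=0\quad\text{in case (1)},\qquad
\int\widetilde F\,\partial_k(wf)\,da=0\quad\text{in case (2)}.
\]
In case (2), $\widetilde F$ has zero distributional derivative and is constant.
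In case (1), $\widetilde F$ is smooth by elliptic regularity. Let
$\chi_r(a)=\chi(a/r)$, with $\chi\in C_c^\infty(E')$ equal to one near the origin.
Taking $f=\chi_r^2\widetilde F$ gives
\[
\int\chi_r^2|\nabla\widetilde F|^2w\,da
\leq4\|F\|_\infty^2\int|\nabla\chi_r|^2w\,da\longrightarrow0
\qquad\text{as }r\to\infty,
\]
so $\widetilde F$ is again constant. In both cases $F$ is almost everywhere a
function of $x'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:markov}]
Let $\Ham_N$, $b_N$, $L_N$ and $\mu_N=Z_N^{-1}e^{-V_N}\mu_0$ be defined with $V_N$ in
place of $V$.

\medskip\noindent\emph{Step 1: the truncated problem.}
On the low modes, $\Ham_N$ is a coercive polynomial, and
$L_N\Ham_N\leq\gamma\Delta_\Pi\Ham_N\leq C_N(\Ham_N+C_N)$. So there is no explosion.
The same holds with $J$ replaced by $-J$. The two generators are formally
adjoint with respect to the weight $e^{-\Ham_N}$. It is then classical that both
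finite dimensional diffusions preserve this weight and that their semigroups
are adjoint. The free flow of the high modes preserves their Gaussian law.
Hence $\mu_N$ is invariant for $X^N$, and the adjoint of its semigroup in
$L^2(\mu_N)$ is obtained by changing $J$ into $-J$.

\medskip\noindent\emph{Step 2: uniform bounds.}
For every event $A$ depending on $(x,W)$ and every $K>0$,
\begin{equation}\label{e:uac}
\Pb_{\mu_0}[A]\leq Z_Ne^K\,\Pb_{\mu_N}[A]+\mu_0(V_N>K),
\end{equation}
where the subscript is the law of $x$. The last term tends to $0$ as
$K\to\infty$, uniformly in $N$. From now on $x$ has law $\mu_0$. By
\eqref{e:uac}, (G2) and the invariance of $\mu_N$, the laws of the $X^N_t$ are
uniformly absolutely continuous with respect to $\mu_0$. For the same reasons,
$\int_0^T|G_N(X^N_t)|\,dt$ is bounded in probability whenever $G_N$ is bounded in
$L^2(\mu_0)$. We apply this to powers of $\|b_N\|_\B$ and of
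$\|\wick{Q(\pi_Nu)}\|_\Cc$. In particular
\[
y^N_t=X^N_t-S_tx=\int_0^tS_{t-r}b_N(X^N_r)\,dr+\zeta_t
\]
is bounded in probability in $C([0,T];\B)$.

\medskip\noindent\emph{Step 3: convergence.}
Let $u^N$ be the field component of $X^N$ and
$\mathcal N_N=\wick{\nabla U(\pi_Nu^N)}$. For $M>N$,
\[
\pi_M\mathcal N_M-\pi_N\mathcal N_N
=\pi_N(\mathcal N_M-\mathcal N_N)+(\pi_M-\pi_N)\mathcal N_M .
\]
We measure these terms in $H^{-\e}$ in case (W) and in $L^2$ in case (S). The
space $\Cc$ is compactly embedded in the chosen space. So, by Step 2, the time
integral of the norm of the last term tends to $0$ in probability as
$N\to\infty$, uniformly in $M$.

In case (W) set $\delta(t)=\|y^M_t-y^N_t\|_\B$. Denoting by $z$ and $\widetilde y^N$
the field components of $S_tx$ and $y^N$, we have
\[
\mathcal N_N=\sum_a\frac1{a!}\,\wick{U^{(a+1)}(\pi_Nz)}\,(\pi_N\widetilde y^N)^a .
\]
The Wick coefficients converge in probability in $L^1(0,T;\Cc)$, by (G1) and the
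invariance of $\mu_0$ under $S_t$. We estimate $\mathcal N_M-\mathcal N_N$ by
\eqref{e:productW} and
\[
\|\pi_M\widetilde y^M-\pi_N\widetilde y^N\|_{H^{1-2\e}}\leq\delta+N^{-\e}\|y^M\|_\B .
\]
In case (S) set $\delta(t)=\|y^M_t-y^N_t\|_{L^2}$ and use
\[
\|\mathcal N_M-\mathcal N_N\|_{L^2}\leq
C\bigl(1+\|\pi_Mu^M\|_\infty+\|\pi_Nu^N\|_\infty\bigr)^{n-2}
\bigl(\delta+\|(I-\pi_N)\pi_Mu^M\|_{L^2}\bigr),
\]
together with Step 2. The finite rank term $\gamma\Pi\nabla\Ham_N$ obeys the same
bounds. In both cases we arrive at
\[
\delta(t)\leq r_{N,M}+\int_0^tA_{N,M}(r)\,\delta(r)\,dr,\qquad t\leq T,
\]
where $\int_0^TA_{N,M}\,dr$ is bounded in probability and $r_{N,M}\to0$ in
probability as $N,M\to\infty$. By Gronwall's lemma, $X^N$ is Cauchy in
probability in $C([0,T];\X)$. Call $X$ the limit.

\medskip\noindent\emph{Step 4: properties of the limit.}
By Lemma \ref{l:lusin}, $b_N(X^N_r)\to b(X_r)$ in probability in $\B$ for each $r$.
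Together with the bounds of Step 2, this gives \eqref{e:mild}. The densities
of $\mu_N$ converge by (G2), so the invariance and the duality of Step 1 pass
to the limit. The flow identity
\[
X^N_{s+t}(x,W)=X^N_t\bigl(X^N_s(x,W),\,W_{s+\cdot}-W_s\bigr)
\]
also passes to the limit, by Lemma \ref{l:lusin} on the product of $\X$ with the
Wiener space. This proves the Markov property. The operators $P_t$ are
contractions because $\mu$ is invariant, and they are strongly continuous
because the paths are continuous. Finally, $L_N\phi\to L\phi$ in every
$L^p(\mu_0)$, so It\^o's formula for $X^N$ yields in the limit
$P_s\phi-\phi=\int_0^sP_rL\phi\,dr$. The same argument applies with $-J$ in place
of $J$, and \eqref{e:generator} follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} A. Agrachev, A. Sarychev,
\emph{Navier--Stokes equations: controllability by means of low modes forcing},
J. Math. Fluid Mech., 7 (2005), 108--152.

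\bibitem{Bo} J. Bourgain,
\emph{Periodic nonlinear Schr\"odinger equation and invariant measures},
Comm. Math. Phys., 166 (1994), 1--26.

\bibitem{CFL} E. Carlen, J. Fr\"ohlich, J. Lebowitz,
\emph{Exponential relaxation to equilibrium for a one-dimensional focusing
non-linear Schr\"odinger equation with noise},
Comm. Math. Phys., 342 (2016), 303--332.

\bibitem{DPD} G. Da Prato, A. Debussche,
\emph{Strong solutions to the stochastic quantization equations},
Ann. Probab., 31 (2003), 1900--1916.

\bibitem{EH} J.-P. Eckmann, M. Hairer,
\emph{Uniqueness of the invariant measure for a stochastic PDE driven by
degenerate noise}, Comm. Math. Phys., 219 (2001), 523--565.

\bibitem{EPR} J.-P. Eckmann, C.-A. Pillet, L. Rey-Bellet,
\emph{Non-equilibrium statistical mechanics of anharmonic chains coupled to two
heat baths at different temperatures},
Comm. Math. Phys., 201 (1999), 657--697.

\bibitem{Fo} S. R. Foguel,
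\emph{Powers of a contraction in Hilbert space},
Pacific J. Math., 13 (1963), 551--562.

\bibitem{FFL} J. Fritz, T. Funaki, J. L. Lebowitz,
\emph{Stationary states of random Hamiltonian systems},
Probab. Theory Related Fields, 99 (1994), 211--236.

\bibitem{GHM} N. Glatt-Holtz, D. Herzog, J. C. Mattingly,
\emph{Scaling and saturation in infinite-dimensional control problems with
applications to stochastic partial differential equations},
Ann. PDE, 4 (2018), article 16.

\bibitem{GKO} M. Gubinelli, H. Koch, T. Oh,
\emph{Renormalization of the two-dimensional stochastic nonlinear wave
equations}, Trans. Amer. Math. Soc., 370 (2018), 7335--7359.

\bibitem{HM1} M. Hairer, J. C. Mattingly,
\emph{Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic
forcing}, Ann. of Math. (2), 164 (2006), 993--1032.

\bibitem{HM2} M. Hairer, J. C. Mattingly,
\emph{A theory of hypoellipticity and unique ergodicity for semilinear
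stochastic PDEs}, Electron. J. Probab., 16 (2011), 658--738.

\bibitem{JP} V. Jak\v{s}i\'c, C.-A. Pillet,
\emph{Ergodic properties of classical dissipative systems I},
Acta Math., 181 (1998), 245--282.

\bibitem{LMW} J. L. Lebowitz, Ph. Mounaix, W.-M. Wang,
\emph{Approach to equilibrium for the stochastic NLS},
Comm. Math. Phys., 321 (2013), 69--84.

\bibitem{LRS} J. L. Lebowitz, H. A. Rose, E. R. Speer,
\emph{Statistical mechanics of the nonlinear Schr\"odinger equation},
J. Statist. Phys., 50 (1988), 657--687.

\bibitem{LWXZZ} Z. Liu, D. Wei, S. Xiang, Z. Zhang, J.-C. Zhao,
\emph{Exponential mixing for random nonlinear wave equations: weak dissipation
and localized control}, 2024, arXiv:2407.15058.

\bibitem{LXZ} Z. Liu, S. Xiang, Z. Zhang,
\emph{Exponential mixing for the stochastic Navier--Stokes equation with
localized noise}, 2026, arXiv:2608.28964.

\bibitem{LO} C. Liverani, S. Olla,
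\emph{Ergodicity in infinite Hamiltonian systems with conservative noise},
Probab. Theory Related Fields, 106 (1996), 401--445.

\bibitem{MV} H. P. McKean, K. L. Vaninsky,
\emph{Statistical mechanics of nonlinear wave equations},
in Trends and perspectives in applied mathematics, vol. 100 of Appl. Math.
Sci., Springer, New York, 1994, 239--264.

\bibitem{OT} T. Oh, L. Thomann,
\emph{Invariant Gibbs measures for the 2-d defocusing nonlinear wave equations},
Ann. Fac. Sci. Toulouse Math., 29 (2020), 1--26.

\bibitem{RT} L. Rey-Bellet, L. E. Thomas,
\emph{Low regularity solutions to a gently stochastic nonlinear wave equation
in nonequilibrium statistical mechanics},
Stochastic Process. Appl., 115 (2005), 1041--1059.

\bibitem{Ro} V. A. Rokhlin,
\emph{Lectures on the entropy theory of measure-preserving transformations},
Russian Math. Surveys, 22, no. 5 (1967), 1--52.

\bibitem{RX} M. Romito, L. Xu,
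\emph{Ergodicity of the 3D stochastic Navier--Stokes equations driven by mildly
degenerate noise}, Stochastic Process. Appl., 121 (2011), 673--700.

\bibitem{Sa} A. Sarychev,
\emph{Controllability of the cubic Schroedinger equation via a low-dimensional
source term}, Math. Control Relat. Fields, 2 (2012), 247--270.

\bibitem{Si} B. Simon,
\emph{The $P(\phi)_2$ Euclidean (quantum) field theory},
Princeton University Press, Princeton, 1974.

\bibitem{To1} L. Tolomeo,
\emph{Unique ergodicity for a class of stochastic hyperbolic equations with
additive space-time white noise}, Comm. Math. Phys., 377 (2020), 1311--1347.

\bibitem{To2} L. Tolomeo,
\emph{Ergodicity for the hyperbolic $P(\Phi)_2$-model}, 2023, arXiv:2310.02190.

\end{thebibliography}
\end{document}
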